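\documentclass[twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{dfn}{Definition}
\newtheorem{rk}{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\Q{{\mathbb Q}}
\newcommand\C{{\mathbb C}}
\newcommand\F{{\mathcal F}}
\newcommand\G{{\mathcal G}}
\newcommand\RR{{\mathcal R}}
\newcommand\e{\epsilon}
\newcommand\op[1]{\operatorname{#1}}
\newcommand\res{\operatorname{res}}
\newcommand\rep{\operatorname{rep}}

\begin{document}

\title{Zimmer's conjecture via angular expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Zimmer's conjecture for piecewise affine and piecewise projective actions, continuous or not, of lattices in split simple Lie groups of higher rank. In particular, such an action of a lattice in $\op{SL}_n(\R)$, $n\ge3$, in dimension $d<n-1$ factors through a finite group. For volume preserving piecewise affine actions $d<n$ suffices. The singularities are resolved in a spherical tower, where an ergodic measure has at most $d$ expansion rates, ordinary and angular together. An entropy argument shows that non-resonance of these rates forces invariance, with no hypothesis on how the measure approaches the singularities. Examples attaining the bounds are given.
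\end{abstract}

\section*{Introduction}

In smooth dynamics entropy is governed by Lyapunov exponents. One of the strongest consequences is the solution of Zimmer's conjecture by Brown, Fisher and Hurtado \cite{BFH1,BFH2,BFH3}: a lattice in $\op{SL}_n(\R)$, $n\ge3$, acts smoothly on a compact manifold of dimension less than $n-1$ only through a finite group. Singularities break the link between entropy and expansion. Kruglikov and Rypdal \cite{KR} showed that a piecewise affine contraction can have positive entropy. They traced the excess to \emph{angular} expansion at singular points, measured on a tower of sphere bundles that goes back to Tsujii \cite{T} and Buzzi \cite{B}. We show that ordinary and angular expansion together control the dynamics firmly enough to prove Zimmer's conjecture for piecewise affine maps.

The smooth theorem has been extended to $C^1$ actions in dimensions below the real rank \cite{BDZ}. For piecewise defined maps, dimension one is well understood, because the number of break points is subadditive \cite{DFG,Co,LMT}. Ye \cite{Y} treated PL homeomorphisms of surfaces other than the torus and the Klein bottle, for a class of lattices containing the finite index subgroups of $\op{SL}_n(\Z)$, $n\ge5$. Results for homeomorphisms in higher dimensions, such as \cite{BV}, rely on torsion and do not pass to finite index subgroups. We know of no earlier result for general piecewise affine actions of these lattices in dimension three or more.

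Our main result, Theorem \ref{th4}, holds for every lattice in a simple linear Lie group of higher rank and allows discontinuous maps. For split groups it covers the whole range of dimensions in Zimmer's conjecture, both with and without an invariant volume.

In the first part of the proof we construct invariant measures. The plan is that of Brown, Rodriguez Hertz and Wang \cite{BRW}: a root that does not resonate with a Lyapunov exponent gives extra invariance. Their proof uses Pesin and Ledrappier--Young theory. For singular maps this theory requires conditions on the mass near the singularities \cite{KS}, whereas our measures come from a compactness argument and may lie entirely on the singular set. We use the tower of \cite{KR} to define the exponents, and replace Pesin theory by a direct estimate of mutual information. The estimate is in the spirit of the invariance principle \cite{L,AV}, but it allows non-zero exponents.

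In the second part we show that the invariant measures sit on finite orbits. Here we use that the matrices of the action have entries in a finitely generated ring. We combine Zimmer's cocycle superrigidity at a continuum of places of this ring with a finiteness lemma modelled on Moriwaki's heights \cite{M}.

\section{Definitions and main results}

\subsection{Piecewise projective transformations}

Let $X\subset\R^d$ be a finite union of compact convex polytopes of dimension $d$. Put $m=d+1$ and identify $\R^d$ with $\{1\}\times\R^d\subset\R^m$, so that points of $X$ are rays in $\R^m$.

\begin{dfn}
A piecewise projective transformation $f$ of $X$ is given by
\begin{enumerate}
\item finitely many disjoint open convex polytopes $Z\subset X$ with dense union;
\item matrices $L_Z\in\op{GL}_m(\R)$ taking the cone over $Z$ onto the cone over an open polytope $f(Z)\subset X$, where the sets $f(Z)$ are disjoint and have dense union.
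\end{enumerate}
\end{dfn}

We identify transformations that agree on a dense open set. They form a group $\op{PProj}(X)$, which contains the group $\op{PAff}^*(X)$ of invertible piecewise affine maps. The matrix $L_Z$ is determined up to a positive factor. For piecewise affine actions we normalize its first row to be $(1,0,\dots,0)$, and otherwise we normalize $|\det L_Z|=1$.

Let $\Gamma$ be a finitely generated group with a homomorphism to $\op{PProj}(X)$. Fix a finite symmetric generating set, with word length $|\gamma|$. Let $\RR\subset\R$ be the ring generated by the entries of the matrices of the generators. Let $K$ be the countable field generated by $\RR$ and the coefficients of the inequalities defining their pieces. Every $\gamma$ then has pieces defined over $K$ and matrices in $\op{GL}_m(\RR)$. Put $q(L)=\|L\|\,\|L^{-1}\|$. For some constant $C_0$,
\begin{equation}\label{e1}
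\gamma\text{ has at most }C_0^{|\gamma|}\text{ distinct matrices, each with }q(L)\le C_0^{|\gamma|}.
\end{equation}

\subsection{The spherical tower and angular expansion}

By a \emph{form} we mean a non-zero linear form on $\R^m$ with coefficients in $K$. A subspace is \emph{rational} if it is cut out by forms.

\begin{dfn}
An order is a set $x$ of forms, called positive, that contains exactly one of $\pm\varphi$ for every form $\varphi$ and is closed under sums and under multiplication by positive elements of $K$.
\end{dfn}

With the topology of pointwise convergence of signs, the orders form a compact metrizable space. The group $\op{GL}_m(K)$ acts on it: $\varphi\in Lx$ if and only if $\varphi\circ L\in x$. The following description is classical for $K=\Q$ \cite{Ro}. It identifies orders with points of a rational version of the tower in \cite{KR}.

\begin{lem}\label{l1}
For every order $x$ there is a unique tuple of unit vectors $v_1,\dots,v_l$ with the following properties. Put $E_0=0$, and let $E_i$ be the smallest rational subspace containing $E_{i-1}$ and $v_i$. Then $v_i\perp E_{i-1}$, $E_l=\R^m$, and $\varphi\in x$ if and only if the first non-zero number among $\varphi(v_1),\dots,\varphi(v_l)$ is positive.
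\end{lem}

\begin{proof}
A linear relation between positive forms with positive real coefficients could be approximated by one with positive coefficients in $K$, which is impossible. Hence there is a unit vector $v_1$ with $\varphi(v_1)\ge0$ for all $\varphi\in x$. Every form with $\varphi(v_1)>0$ is then positive, and $v_1$ is unique because forms are dense in the dual space. The forms vanishing at $v_1$ are the forms on $\R^m/E_1\cong E_1^\perp$. Repeat the argument there.
\end{proof}

Thus finitely many forms have the same signs at $x$ as on an open set around $v_1+tv_2+\dots+t^{l-1}v_l$, for small $t>0$. Conversely, a vector lying on no rational hyperplane defines an order. So a Boolean combination of finitely many sign conditions is satisfied by some order if and only if it is satisfied on a non-empty open subset of $\R^m$.

Consequently each piece $Z$ determines a closed and open set $\hat Z$ of orders. The union $\hat X=\bigsqcup\hat Z$ does not depend on the partition, and $\Gamma$ acts on the compact space $\hat X$ by homeomorphisms:
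$$
\gamma x=c(\gamma,x)\,x,\qquad c(\gamma,x)=L_Z\ \text{ for }x\in\hat Z .
$$
Here $c$ is a cocycle, locally constant in $x$. The points of $X$ lying on no rational hyperplane embed equivariantly in $\hat X$, with dense image.

The map $\theta(x)=(v_1,\dots,v_l,0,\dots,0)\in\R^{m^2}$ is Borel and injective. The flag $E(x)=(E_i)$ takes countably many values. Put $V_i(x)=E_i\cap E_{i-1}^\perp\cong E_i/E_{i-1}$. A matrix $L\in\op{GL}_m(K)$ induces maps $L_i:V_i(x)\to V_i(Lx)$ with $q(L_i)\le q(L)$, and $v_i(Lx)=L_iv_i/|L_iv_i|$.

\begin{dfn}
The tangent space at $x$ is $T_x=\bigoplus_i v_i\wedge V_i(x)$. The derivative $D(L,x):T_x\to T_{Lx}$ acts on the $i$-th summand as $\Lambda^2L_i/|L_iv_i|^2$.
\end{dfn}

The first summand records expansion along the smallest rational subspace through the point. The others record angular expansion across it. The chain rule holds, $\|D(L,x)^{\pm1}\|\le q(L)^2$, and
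\begin{equation}\label{e2}
\dim T_x=\sum_i(\dim V_i-1)=m-l\le d .
\end{equation}
The derivative also describes finite displacements. Let $E(x)=E(x')$, and write $v=v_i(x)$, $v'=v_i(x')$. Directly from the definitions,
\begin{gather}
v_i(Lx)\wedge v_i(Lx')=\frac{|L_iv|}{|L_iv'|}\;D(L,x)(v\wedge v'),\label{e3}\\
\Bigl|\log\frac{|L_iv|}{|L_iv'|}\Bigr|\le\min\bigl\{q(L)\,|v-v'|,\ \log q(L)\bigr\},\label{e4}
\end{gather}
and $|v_i(Lx)-v_i(Lx')|\le2q(L)|v-v'|$.

\subsection{Expansion rates and resonances}\label{S13}

From now on $G$ is a connected simple linear Lie group of real rank at least two, and $\Gamma\subset G$ is a lattice. Let $AN$ be the solvable factor of an Iwasawa decomposition. We regard the restricted roots as homomorphisms $A\to\R$. For a root $\alpha$, let $U^\alpha$ be the connected subgroup whose Lie algebra is the \emph{coarse root space} $\bigoplus_{t>0}\mathfrak g_{t\alpha}$.

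\begin{dfn}
Let $\res(G)$ be the least number of coarse root spaces not contained in a proper standard parabolic subalgebra of $\mathfrak g$. Let $\rep(G)$ be the least dimension of a non-trivial complex representation of $\mathfrak g$.
\end{dfn}

The first number is the minimal resonant codimension of \cite{BRW}. If $G$ is split, $\res(G)$ is the least dimension of a flag manifold of $G$, and $\rep(G)$ is the least dimension of a non-trivial real representation. The two numbers are $n-1$ and $n$ for $\op{SL}_n(\R)$, and $2n-1$ and $2n$ for $\op{Sp}_{2n}(\R)$.

Let $S\subset\hat X$ be non-empty, closed and invariant. The group $G$ acts from the left on the suspension
$$
Y=(G\times S)\big/\,(g,x)\sim(g\gamma,\gamma^{-1}x).
$$
We write $\bar y\in G/\Gamma$ for the projection of $y\in Y$. Give $G$ a right invariant Riemannian metric, and let $\Delta(g\Gamma)$ be the distance from the identity to $g\Gamma$. Choose a Borel map $\kappa:G\to\Gamma$ such that $\kappa(g\gamma)=\kappa(g)\gamma$ and $g\kappa(g)^{-1}$ lies within $\Delta(g\Gamma)+1$ of the identity. For $y=[g,x]$ and $b\in G$ put
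$$
\xi(y)=\kappa(g)x,\qquad \beta(b,y)=\kappa(bg)\kappa(g)^{-1}.
$$
Then $\beta$ is a cocycle depending only on $b$ and $\bar y$, and $\xi(by)=\beta(b,y)\xi(y)$.

The word metric of $\Gamma$ is quasi-isometric to the metric induced from $G$ \cite{LMR}, and $\Delta$ has exponentially decaying tails for the Haar measure \cite{KM}. Hence for each compact $B\subset G$
\begin{equation}\label{e5}
\sup_{b\in B}|\beta(b,y)|\le C_B\bigl(1+\Delta(\bar y)\bigr)\in L^1(G/\Gamma).
\end{equation}
We abbreviate $D\bigl(c(\beta(b,y),\xi(y)),\xi(y)\bigr)$ to $D(b,y)$.

Let $\mu$ be an $A$-invariant, $A$-ergodic probability measure on $Y$ that projects to the Haar measure. By the Oseledets theorem for abelian groups (see \cite{BRW}), the bundle $T_{\xi(y)}$ has a measurable $A$-invariant splitting with the following property. To each summand corresponds a continuous homomorphism $\chi:A\to\R$, such that every $a\in A$ has the single Lyapunov exponent $\chi(a)$ on that summand. We call these $\chi$ the \emph{expansion rates} of $\mu$. By (\ref{e2}) there are at most $d$ of them.

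\begin{theorem}\label{th1}
If a root $\alpha$ is not proportional to any non-zero expansion rate of $\mu$, then $\mu$ is $U^\alpha$-invariant.
\end{theorem}

\begin{theorem}\label{th2}
If $d<\res(G)$, then every non-empty closed invariant subset of $\hat X$ carries a $\Gamma$-invariant probability measure.
\end{theorem}

\subsection{Finite orbits and Zimmer's conjecture}

\begin{theorem}\label{th3}
Suppose that $d+1<\rep(G)$, or that the action is piecewise affine and $d<\rep(G)$. Then every ergodic $\Gamma$-invariant probability measure on $\hat X$ is carried by a finite orbit. Every point with a finite orbit has a neighborhood that is fixed pointwise by its stabilizer.
\end{theorem}

The following is our main result.

\begin{theorem}\label{th4}
Let $\Gamma$ be a lattice in a connected simple linear Lie group $G$ of real rank at least two, and let $\dim X=d$.
\begin{enumerate}
\item If $d<\res(G)$, then every homomorphism $\Gamma\to\op{PProj}(X)$ has finite image.
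\item If $d<\rep(G)$, then every homomorphism $\Gamma\to\op{PAff}^*(X)$ that preserves a probability measure equivalent to the Lebesgue measure has finite image.
\end{enumerate}
\end{theorem}

\begin{cor}\label{c1}
Every action of $\Gamma$ by PL homeomorphisms of a compact PL manifold of dimension $d<\res(G)$ factors through a finite group. For volume preserving actions $d<\rep(G)$ suffices.
\end{cor}

\begin{cor}\label{c2}
Let $n\ge3$. The least dimension of a piecewise projective action with infinite image is $n-1$ for every lattice in $\op{SL}_n(\R)$. The least dimension of a volume preserving piecewise affine action with infinite image is $n$ for every finite index subgroup of $\op{SL}_n(\Z)$.
\end{cor}

\begin{cor}\label{c3}
Every action of $\Gamma$ by piecewise isometries in dimension $d<\rep(G)$ factors through a finite group. For $d=2$ this applies to all $G$.
\end{cor}

\begin{rk}
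Two cases remain open. For non-split $G$, the number $\res(G)$ is in general smaller than the bound predicted by Zimmer's conjecture. For lattices in $\op{SL}_n(\R)$, we do not decide whether piecewise \emph{affine} actions with infinite image exist in dimension exactly $n-1$. They exist in dimension $n$, see Example 2.
\end{rk}

\section{Proof of the theorems}

\subsection{Proof of Theorem \ref{th1}}

Write $U=U^\alpha$. By the hypothesis there is $a\in A$ with $\alpha(a)=0$ and $\chi(a)\ne0$ for every non-zero rate $\chi$. Choose also $s\in A$ with $\alpha(s)<0$. Thus $a$ commutes with $U$, and conjugation by $s$ contracts $U$.

We blur the base point along $U$ and ask how much the fiber coordinate reveals about the blur. If $\mu$ is not invariant, it reveals a definite amount at each step of $s$. We will see that all this information can be read from an orbit segment of $a$, which can hold only a sublinear amount.

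Let $\lambda$ be a probability measure on $U$ with a smooth compactly supported density. Let $y$ have law $\mu$, and let $u_j$, $j\in\Z$, have law $\lambda$, all independent. Put
$$
y_j=u_js^jy,\qquad x_j=\xi(y_j),\qquad b_j=u_{j+1}su_j^{-1},\qquad \gamma_j=\beta(b_j,y_j).
$$
This is a stationary process with $y_{j+1}=b_jy_j$ and $x_{j+1}=\gamma_jx_j$. Each $\bar y_j$ is Haar distributed, so $|\gamma_j|$ is integrable by (\ref{e5}).

Let $\F_j$ be the $\sigma$-algebra generated by $\bar y_j,b_j,b_{j+1},\dots$. Then $\F_{j+1}\subset\F_j$, and $\gamma_j$ is $\F_j$-measurable. Since
$$
b_{j-1}\cdots b_{j-n}\,s^{-n}=u_j\,s^nu_{j-n}^{-1}s^{-n}\longrightarrow u_j\qquad(n\to\infty),
$$
the $\F_j$ together generate the $\sigma$-algebra $\F$ of $\bar y$ and all the $u_j$.

For $\rho\le1$ a power of two, let $[x]_\rho$ be the dyadic cube of side $\rho$ containing $\theta(x)$. There are at most $(3/\rho)^{m^2}$ such cubes. For a countably valued random variable $W$ and $\sigma$-algebras $\G\subset\G'$, put
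$$
I(W;\G'|\G)=H(W|\G)-H(W|\G')\ge0 .
$$
Adjoining a variable $F$ to $W$ does not decrease this quantity, and increases it by at most $H(F|\G\vee W)$. All conditional entropies below are finite by (\ref{e1}) and (\ref{e5}).

\begin{lem}\label{l2}
If $I([x_0]_\rho;\F_{-1}|\F_0)=0$ for all $\rho$, then $\mu$ is $U$-invariant.
\end{lem}

\begin{proof}
The cubes generate the Borel sets of $\hat X$. So by stationarity $x_j$ has the same conditional law given $\F_{j-1}$ as given $\F_j$. For $j\le0$, the point $x_0$ is the image of $x_j$ under an $\F_j$-measurable element of $\Gamma$, so the same is true of $x_0$. Letting $j\to-\infty$, we see that the law of $x_0$ given $\F$ is $\F_0$-measurable.

Disintegrate $\mu$ into measures $\mu_g$ on $S$, $g\in G$, with $\mu_{g\gamma}=\gamma^{-1}_*\mu_g$. Put $g_j=u_js^jg$. The law of $x_0$ given $\F$ is $\kappa(g_0)_*\mu_g$, and $\F_0$ is generated by $g_0\Gamma$ and the elements $g_{j+1}g_j^{-1}$, $j\ge0$. Hence there is a Borel map $\Psi$ with
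$$
\mu_g=\Psi(g_0,g_1,\dots)\quad\text{for almost all }g\text{ and }(u_j).
$$
Replacing $g$ by $hg$, $h\in U$, has the same effect on this sequence as replacing each $u_j$ by $u_j(s^jhs^{-j})$. It therefore changes the law of $(g_j)_{j\ge0}$ in total variation by at most
$$
C\sum_{j\ge0}\op{dist}(s^jhs^{-j},1)\le C'\op{dist}(h,1).
$$
For small $h$ the two laws are not mutually singular, and so $\mu_{hg}=\mu_g$ for almost every $g$. Small elements generate $U$.
\end{proof}

Assume now that $\delta:=I([x_0]_{\rho_0};\F_{-1}|\F_0)>0$ for some $\rho_0$. We will reach a contradiction. Record a backward step of the process by
$$
F_j=\bigl(c(\gamma_j^{-1},x_{j+1}),\ [x_j]_{\rho_0}\bigr).
$$

\begin{lem}\label{l3}
There is $\eta>0$ with the following property. Let $\G\supset\F_j$ be a $\sigma$-algebra such that, with probability at least $1-\eta$, the point $\theta(x_{j+1})$ lies within $\eta$ of its conditional expectation given $\G$. Then $H(F_j|\G)\le\delta/2$.
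\end{lem}

\begin{proof}
The variable $F_j$ is a fixed Borel function of $(\gamma_j,\theta(x_{j+1}))$, and the law of this pair does not depend on $j$. Given $\zeta>0$, Lusin's theorem provides a compact subset of $\Gamma\times\R^{m^2}$, of probability at least $1-\zeta$, on which this function is locally constant. Choose $\eta\le\zeta$ so small that points of this set with the same $\gamma$ and different values are more than $2\eta$ apart. Then $F_j$ agrees with a $\G$-measurable variable outside an event $B$ of probability at most $2\zeta$. By (\ref{e1}),
$$
H(F_j|\G)\le H(1_B)+\int_B\log\bigl(C_0^{|\gamma_j|}(3/\rho_0)^{m^2}\bigr).
$$
Since $|\gamma_j|$ is integrable, the right hand side tends to zero with $\zeta$.
\end{proof}

Next, for a dyadic scale $r$, record the $a$-orbit of $y_0$ by
$$
X_t=\bigl(c(\beta(a,a^ty_0),\xi(a^ty_0)),\ [\xi(a^ty_0)]_r\bigr),\qquad t\in\Z,
$$
and write $X^n=(X_{-n},\dots,X_n)$.

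\begin{lem}\label{l4}
For every fixed $r$ we have $I(X^n;\F|\F_0)=o(n)$.
\end{lem}

\begin{proof}
Let $\G\subset\F_0$ be generated by $\bar y_0$. As $X^n$ is a function of $(y,u_0)$ and the other $u_j$ are independent of this pair,
$$
I(X^n;\F|\F_0)\le H(X^n|\G)-H(X^n|\G\vee u_0).
$$
The measure preserving map $(y,u_0)\mapsto(ay,u_0)$ sends $y_0$ to $ay_0$, because $a$ commutes with $U$. It shifts the sequence $(X_t)$, preserves $\G$ and fixes $u_0$. So for every $\sigma$-algebra $\mathcal U\subset\sigma(u_0)$,
$$
\frac1{2n+1}H(X^n|\G\vee\mathcal U)\longrightarrow H(X_0\,|\,\G\vee\mathcal U\vee X_{-1}\vee X_{-2}\vee\cdots).
$$
If $\mathcal U$ is finite, the limit is the same as for trivial $\mathcal U$, since the entropies on the left differ by at most $H(\mathcal U)$. Let finite algebras increase to $\sigma(u_0)$ and apply martingale convergence to the right hand side.
\end{proof}

We now fix the remaining parameters. Choose $0<\sigma\le1\le\Lambda$ with $|\chi(a)|\ge\sigma$ and $|\chi(s)|\le\Lambda$ for all non-zero rates $\chi$, and put
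$$
\tau=\frac{\sigma}{2\Lambda},\qquad \e=\min\Bigl\{\frac\sigma4,\ \frac{\tau\delta}{4m^2}\Bigr\}.
$$
Let $q_t$ be the value of $q$ on the matrix in $X_t$, and put $\psi_t=\min\{\sqrt m\,r\,q_t,\ \log q_t\}$. By dominated convergence we can fix $r$ so that the mean of $\psi_t$ is at most $\e\eta/12$. Fix a finite set of flags that contains $E(x_0)$ with probability at least $1-\eta/4$. Let $E^*$ equal $E(x_0)$ when it lies in this set, and an extra symbol otherwise.

For large $n$ take a dyadic $\rho\in(e^{-\e n}/2,\,e^{-\e n}]$, put $k=\lfloor\tau n\rfloor$, and define
$$
W_0=\bigl(X^n,\ [x_0]_\rho,\ E^*\bigr),\qquad W_j=(W_{j+1},F_j)\quad\text{for }-k\le j<0 .
$$
All elements of $\Gamma$ that enter the definition of $W_j$ are $\F_j$-measurable. Once they are known, $W_j$ is a function of $x_j$. Let $C_j\subset\hat X$ be the level set of this function that contains $x_j$. It is determined by $\F_j\vee W_j$.

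\begin{lem}\label{l5}
For large $n$, with probability at least $1-\eta$, all the sets $\theta(C_j)$, $-k\le j\le0$, have diameter at most $\eta$.
\end{lem}

\begin{proof}
By Markov's inequality, with probability at least $1-\eta/2$ we have both $E^*=E(x_0)$ and $\sum_{|t|\le n}\psi_t\le\e n$. We work on this event. The terms $o(n)$ below depend only on $y$ and $(u_j)$, and hold almost surely. By (\ref{e5}) and the ergodic theorem, the following are $e^{o(n)}$, uniformly in $|t|\le n$ and $|j|\le k$: the norms of $D(u_0,a^ty)^{\pm1}$ and $D(u_j,s^jy)^{\pm1}$, and the value of $q$ on the matrix in $F_j$.

Take a point of $C_J$, where $-k\le J\le0$. Let $x_j'$, $J\le j\le0$, be its images under the group elements that take $x_J$ to $x_j$. Then $x_0'$ has the same flag as $x_0$. It also follows the same matrices as $x_0$, for $n$ steps of $a$ in both directions and for $|J|$ backward steps of the process. Fix a level $i$ of the tower and put
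$$
w=v_i(x_0)\wedge v_i(x_0')\in T_{x_0},\qquad \tilde w=D(u_0,y)^{-1}w .
$$
The cube $[x_0]_\rho$ is common to both points, so $|\tilde w|\le e^{-\e n+o(n)}$.

Along the $a$-orbit the two points stay in common cubes of side $r$. The scalar factor in (\ref{e3}) is multiplicative along orbits, and by (\ref{e4}) its logarithm changes by at most $\psi_t$ in step $t$. The left hand side of (\ref{e3}) has norm at most one. Hence $|D(a^{\pm n},y_0)w|\le e^{\e n}$. Since $a$ commutes with $u_0$, this gives
$$
|D(a^{\pm n},y)\tilde w|\le e^{\e n+o(n)}.
$$
Write $\tilde w=w^++w^0+w^-$ according to the sign of the Lyapunov exponent of $a$. By the Oseledets theorem,
$$
|w^\pm|\le e^{(\e-\sigma)n+o(n)},\qquad |w^0|\le e^{-\e n+o(n)}.
$$
By the choice of $a$, the vector $w^0$ lies in the summands with $\chi=0$, where $s$ has exponent zero too. Therefore, for $-k\le j\le0$,
$$
|D(s^j,y)\tilde w|\le e^{\Lambda k+(\e-\sigma)n+o(n)}+e^{-\e n+o(n)}\le e^{-\e n+o(n)}.
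$$
The same bound holds after applying $D(u_j,s^jy)$. The resulting vector is the image of $w$ under the derivative from $x_0$ to $x_j$.

Put $d_j=|v_i(x_j)-v_i(x_j')|$. We claim that $d_j\le e^{-\e n/2}$ for $J\le j\le0$ when $n$ is large. This is clear for $j=0$. Suppose it holds at times $j+1,\dots,0$. By (\ref{e4}), the logarithm of the scalar factor from time $0$ to time $j$ is at most $ke^{o(n)}e^{-\e n/2}\le1$ in absolute value. So (\ref{e3}) gives
$$
|v_i(x_j)\wedge v_i(x_j')|\le e^{-\e n+o(n)}.
$$
Also $d_j\le e^{o(n)}d_{j+1}\le1$, and for unit vectors at distance at most one, the distance is at most twice the norm of the wedge product. This proves the claim.

The estimates are uniform in $i$, in $J$ and in the point of $C_J$. The threshold for $n$ is almost surely finite, and the lemma follows.
\end{proof}

Put $\Phi_j=I(W_j;\F|\F_j)$. Lemma \ref{l4} and the count of cubes give
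\begin{equation}\label{e6}
\Phi_0\le m^2\e n+o(n)\le\tfrac14\tau\delta n+o(n).
\end{equation}
On the other hand, for $-k\le j<0$ the variable $W_{j+1}$ determines $[x_{j+1}]_{\rho_0}$. By stationarity,
\begin{align*}
\Phi_{j+1}&=I(W_{j+1};\F_j|\F_{j+1})+I(W_{j+1};\F|\F_j)\\
&\ge\delta+\Phi_j-H(F_j\,|\,\F_j\vee W_{j+1}).
\end{align*}
Given $\F_j\vee W_{j+1}$, the law of $x_{j+1}$ is carried by $C_{j+1}$. So Lemmata \ref{l5} and \ref{l3} bound the last entropy by $\delta/2$. Summing over $j$ we get $\Phi_0\ge\lfloor\tau n\rfloor\delta/2$, which contradicts (\ref{e6}) for large $n$. Hence Lemma \ref{l2} applies, and the theorem is proved. \qed

\subsection{Proof of Theorem \ref{th2}}

Form the suspension $Y$ of the given set $S$. The probability measures on $Y$ that project to the Haar measure form a non-empty compact convex set, on which $G$ acts continuously. The amenable group $AN$ has a fixed point there. Let $\mu$ be an extreme fixed point.

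The measure $\mu$ is $AN$-ergodic. Indeed, $AN$ is ergodic on $G/\Gamma$ by Moore's theorem, so the normalized restriction of $\mu$ to an invariant set of positive measure again projects to the Haar measure. By the Mautner phenomenon, $A$-invariant functions in $L^2(\mu)$ are $N$-invariant. Thus $\mu$ is $A$-ergodic.

There are at most $d$ expansion rates, and each non-zero rate is proportional to the roots of at most one negative coarse root space. By Theorem \ref{th1}, the Lie algebra of the stabilizer of $\mu$ contains $\mathfrak a$, $\mathfrak n$ and all but at most $d$ of the negative coarse root spaces. Let $\mathfrak h$ be the subalgebra that these generate.

Let $\mathfrak m$ be the compact part of the centralizer of $\mathfrak a$. It normalizes $\mathfrak h$. So $\mathfrak m+\mathfrak h$ is a subalgebra containing $\mathfrak m+\mathfrak a+\mathfrak n$, that is, a standard parabolic subalgebra. As $d<\res(G)$, it equals $\mathfrak g$. Then $\mathfrak h$ is a non-zero ideal, and $\mathfrak h=\mathfrak g$.

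Thus $\mu$ is $G$-invariant. The fiber measure $\mu_g$ is almost everywhere constant, and by equivariance it is $\Gamma$-invariant. \qed

\subsection{Proof of Theorem \ref{th3}}

We first describe the places of $\RR$. By Noether normalization there is an integer $k\ge1$ such that $\RR[1/k]$ is a finite module over a polynomial subring $B=\Z[1/k][t_1,\dots,t_e]$. Let $p$ range over $\infty$ and the primes dividing $k$, and let $J$ be the number of these places. Put
$$
\Q_\infty=\R,\qquad \Omega_\infty=[-M,M]^e,\qquad \Omega_p=\Z_p^e\quad(p<\infty),
$$
with normalized Lebesgue or Haar measure. The constant $M$ is chosen below.

For $t\in\Omega_p$, evaluation at $t$ has finitely many extensions to homomorphisms $\iota:\RR[1/k]\to\overline\Q_p$. Each takes values in a local field. Put $|z|_{p,t}=\max_\iota|\iota(z)|_p$. The minimal polynomial $P_z$ of $z$ over the fraction field of $B$ has coefficients in $B$ and bounded degree. The numbers $\iota(z)$ are exactly the roots of $P_z$ evaluated at $t$. In particular $|z|_{p,t}$ is continuous in $t$.

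\begin{lem}\label{l6}
One can choose $M$ so that, for every $C$, only finitely many $z\in\RR$ have the following property: for every $p$, the inequality $|z|_{p,t}\le C$ holds on at least half of $\Omega_p$.
\end{lem}

\begin{proof}
Every coefficient of $P_z$ is bounded on these sets by a constant $C'\ge1$ depending only on $C$. So it suffices to show that finitely many $f\in B$ satisfy such bounds.

Let $f\ne0$ be a polynomial over $\Q_p$ of degree $n$, and let $\|f\|_p$ be the largest absolute value of its coefficients. On $[-1,1]^e$, respectively $\Z_p^e$, we have
$$
\sup\log|f|_p\le\log\|f\|_p+c_1n,\qquad \int\log|f|_p\ge\log\|f\|_p-c_1n,
$$
where $c_1$ depends only on $e$ and $k$. The first inequality is clear. In one variable, the second follows by factoring $f$ and using $\int\log|t-\omega|_p\,dt\ge\log^+|\omega|_p-\op{const}$. The general case follows by integrating one variable at a time. If $|f|_p\le C'$ on half of the domain, the two inequalities give
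$$
\|f\|_p\le C'e^{3c_1n}.
$$

Apply this to $f(Mt)$ for $p=\infty$ and to $f$ for the other places. If $f_*\in\Z[1/k]$ is a non-zero coefficient of top degree, then
$$
1\le\prod_p|f_*|_p\le M^{-n}\bigl(C'e^{3c_1n}\bigr)^J.
$$
With $\log M=3c_1J+1$ we get $n\le J\log C'$. All coefficients of $f$ are then bounded at all $J$ places, which leaves finitely many possibilities.
\end{proof}

Let $\nu$ be an ergodic invariant probability measure on $\hat X$. Replacing $G$ by a finite cover and $\Gamma$ by its preimage, we may assume that $G$ is the group of real points of a simply connected algebraic group. We use cocycle superrigidity in the following form \cite[Theorem 1.4]{FM}, see also \cite{Z}. Let $H$ be the group of points of an algebraic group over a local field of characteristic zero. Then every log-integrable $H$-valued cocycle over $(\Gamma,\nu)$ is measurably cohomologous to the product of a continuous homomorphism $\pi:G\to H$ and a cocycle with values in a compact subgroup.

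Apply this to $\iota\circ c$, with $H=\op{GL}_m$, or with $H$ the affine group in the piecewise affine case. Integrability holds because $c(\gamma,\cdot)$ takes finitely many values. If $p<\infty$, then $\pi$ is trivial because $G$ is connected. If $p=\infty$, it is trivial by the bound on $d$. In the affine case this bound kills the linear part of $\pi$, and $G$ has no non-trivial homomorphism to the translations. Thus
$$
\iota(c(\gamma,x))=\phi(\gamma x)^{-1}\,(\text{bounded matrix})\,\phi(x)
$$
for a measurable map $\phi$.

Let $\|c\|_{p,t}$ be the largest value of $|\cdot|_{p,t}$ on the entries of $c$. As $\nu$ is invariant, for every $p$ and $t$ we obtain
$$
\sup_{\gamma\in\Gamma}\ \nu\{x:\|c(\gamma,x)\|_{p,t}>C\}\longrightarrow0\qquad(C\to\infty).
$$
The left hand side is a Borel function of $t$. Given $\e>0$, dominated convergence provides $C$ such that its mean over each $\Omega_p$ is at most $\e/2J$. By Fubini's theorem and Markov's inequality, for each $\gamma$ and all $x$ outside a set of measure $\e$, every entry of $c(\gamma,x)$ has the property in Lemma \ref{l6}. So there is a finite set $\mathcal L_\e$ of matrices with
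\begin{equation}\label{e7}
\nu\{x:c(\gamma,x)\in\mathcal L_\e\}\ge1-\e\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

Let $\omega_n$ be the lazy simple random walk on $\Gamma$. By (\ref{e7}), $\omega_nx$ lies in the finite set $\mathcal L_{1/2}\,x$ with probability at least $1/2$, on average over $x$. If the orbit of $x$ is infinite, this probability tends to zero, because the Markov operator on $\ell^2(\Gamma x)$ is a positive contraction without invariant vectors. Hence the points with finite orbits have positive measure. By ergodicity $\nu$ is carried by one finite orbit.

Finally, let $x$ have a finite orbit, with stabilizer $\Gamma_x$. Apply (\ref{e7}) to the uniform measure on this orbit, with $\e<1/|\Gamma x|$. It shows that the homomorphism $\gamma\mapsto c(\gamma,x)$ has finite image on $\Gamma_x$.

A matrix $L$ of finite order that preserves an order is the identity. Otherwise $\varphi\circ L-\varphi$ is positive for some $\varphi$, and summing its images over a period shows that $0$ is positive. Thus $c(\gamma,x)$ is the identity for all $\gamma\in\Gamma_x$. Since $\Gamma_x$ is finitely generated and $c$ is locally constant, $\Gamma_x$ fixes a neighborhood of $x$. \qed

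\subsection{Proof of Theorem \ref{th4}}

First, $\rep(G)\ge\res(G)+1$. To see this, let $\varpi\ne0$ be the highest restricted weight of a non-trivial irreducible representation. Then $\varpi-\alpha$ is also a weight whenever $\langle\varpi,\alpha\rangle>0$. The corresponding roots $-\alpha$ are those omitted by a proper standard parabolic subalgebra, so there are at least $\res(G)$ of them. Hence Theorem \ref{th3} applies in both cases.

Let $\Gamma_k$ be the intersection of all subgroups of index at most $k$. It is normal and has finite index. Its set of fixed points in $\hat X$ is closed and invariant, and it is open by Theorem \ref{th3}. The complements $S_k$ form a decreasing sequence of closed and open invariant sets. Their intersection $S$ contains no finite orbit. By Theorem \ref{th3} and the ergodic decomposition, $S$ carries no invariant probability measure.

Suppose that all $S_k$ are non-empty. By compactness so is $S$. In the first case this contradicts Theorem \ref{th2}. In the second case, the invariant measure on $X$ vanishes on rational hyperplanes, so it lifts to an invariant measure on $\hat X$. The lift gives positive mass to every non-empty open set. Its normalized restrictions to the sets $S_k$ accumulate on an invariant probability measure on $S$, again a contradiction.

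So some $\Gamma_k$ acts trivially on $\hat X$, and therefore on $X$. \qed

\section{Proof of the corollaries}

For Corollary \ref{c1}, triangulate the manifold and place its $d$-simplices disjointly in $\R^d$, with union $X$. This embeds the group of PL homeomorphisms in $\op{PAff}^*(X)$. An invariant volume becomes a measure equivalent to the Lebesgue measure, so Theorem \ref{th4} applies.

Corollary \ref{c2} follows from Theorem \ref{th4} and Examples 1 and 2 below. Corollary \ref{c3} follows from the second part of Theorem \ref{th4}, since invertible piecewise isometries preserve the Lebesgue measure and $\rep(G)\ge\res(G)+1\ge3$.

\section{Examples}

\noindent{\bf Example 1:} Identify the sphere of rays in $\R^n$ with the boundary of the cube $[-1,1]^n$, and lay out its facets in $\R^{n-1}$. Then $\op{SL}_n(\R)$ acts faithfully by piecewise projective transformations in dimension $n-1$. So the first bound in Theorem \ref{th4} is sharp for every lattice in $\op{SL}_n(\R)$. Restricting to $\op{Sp}_{2n}(\R)\subset\op{SL}_{2n}(\R)$ shows that it is sharp for lattices in that group too.

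\medskip
\noindent{\bf Example 2:} The action of $\op{SL}_n(\Z)$ on the torus is piecewise affine on $[0,1]^n$ and preserves volume. Together with the action of $\op{Sp}_{2n}(\Z)$ on $[0,1]^{2n}$, it shows that the second bound is sharp. An arbitrary lattice in $\op{SL}_n(\R)$ acts faithfully by PL homeomorphisms on the Hopf manifold $(\R^n\setminus0)/(z\sim2z)$, which has the polyhedral fundamental domain $[-2,2]^n\setminus(-1,1)^n$.

\medskip
\noindent{\bf Example 3:} The angular rates cannot be left out of Theorem \ref{th1}. In the torus action of Example 2, let $S\subset\hat X$ consist of the orders whose first vector $v_1$ is a vertex of the cube. This set is closed and invariant. On it $E_1$ is a line, so the first level of the tower has no expansion rates at all. Yet the second vector gives an equivariant map from $S$ onto the sphere of directions at the origin, which has no invariant probability measure. Hence $S$ has none either. All the resonances here come from angular expansion, the mechanism that produces multiplicity entropy in \cite{KR}.

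\medskip
\noindent{\bf Example 4:} The number of pieces must be finite. Cut $[0,1]$ into countably many intervals indexed by the elements of an infinite countable group, and let the group permute them by increasing affine maps. This action is faithful. So with countably many pieces every lattice acts faithfully in dimension one.

\end{document}
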